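\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\buil}{\mathcal{B}}
\newcommand{\apart}{\mathcal{A}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\WF}{\mathcal{WF}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cind}{\textrm{c-}\mathrm{Ind}}
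\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Turn}{\mathrm{Turn}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\triv}{\mathbf{1}}

\begin{document}

\title[Branching rules on the full maximal compact subgroup]{The local character expansion as branching rules: reductive groups and the full maximal compact subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a nonarchimedean local field whose characteristic is zero or very good; the residual characteristic is arbitrary. We attach representations of each maximal compact subgroup $K$ to nilpotent coadjoint orbits equipped with a representation of a compact subgroup of the centralizer. We prove that the restriction to $K$ itself of any representation of $G$ of finite length is a finite integer combination of these. For representations of bounded depth we obtain a direct sum decomposition. In characteristic zero, each term lies along its orbit, and the leading coefficients are the multiplicities in the generalized Whittaker models. Expansions of this kind were known for $\SL(2)$ and closely related groups, and, on a small subgroup of $K$, for inner forms of $\GL(n)$.
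\end{abstract}
\maketitle

\section{Introduction}

Near the identity, the character of an irreducible representation $\pi$ of a reductive $p$-adic group $G$ is governed by finitely many numbers $c_\orb(\pi)$, one for each nilpotent coadjoint orbit $\orb$. This is the local character expansion of Howe and Harish-Chandra \cite{HC}. For $G=\SL(2,F)$ and $p\neq 2$, Nevins \cite[Theorem 1.1]{Ne} turned it into a statement about representations. She attached to each $\orb$ and each vertex $x$ of the building a representation $\tau_x(\orb)$ of the maximal compact subgroup $G_x$. She then proved that if $\pi$ has depth $r$, its restriction to the Moy--Prasad subgroup $G_{x,r+}$ is an integer combination of the restrictions of the $\tau_x(\orb)$, with leading coefficients $c_\orb(\pi)$.

In this paper we prove an expansion of this kind that holds on \emph{all of $G_x$}, for every connected reductive group and in every residual characteristic. No finite list of representations can suffice on $G_x$: already for $\SL(2,F)$, each supercuspidal representation induced from $G_x$ has a component that occurs in no other irreducible representation. The orbits must therefore carry more information.

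An \emph{orbit datum} $\delta$ (Definition~\ref{D:datum}) consists of a nilpotent element $X\in\g^*$ with a Jacobson--Morozov grading, a point $z$ of the building, and an irreducible genuine representation $\rho$ of $\widetilde R_z$. Here $R$ is the reductive centralizer of $X$, $R_z$ is the compact open subgroup fixing $z$, and the tilde denotes the metaplectic cover. Only finitely many pairs $(X,z)$ are used, up to conjugacy. We put $\orb_\delta=G\cdot X$. The group $\widetilde R$ acts on the generalized Whittaker model $\Wh_X(\pi)$, and $\WF(\pi)$ denotes the set of maximal orbits in the local character expansion of $\pi$.

\begin{theorem}\label{T:main}
Let $G$ be a connected reductive group over a nonarchimedean local field $F$ whose characteristic is zero or very good for $G$. To each orbit datum $\delta$ and each point $x$ of the building one can attach an admissible representation $\tau_x(\delta)$ of $G_x$ such that the following hold.
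\begin{enumerate}[(a)]
\item For every smooth complex representation $\pi$ of $G$ of finite length there are integers $c_\delta(\pi)$, almost all zero and independent of $x$, such that in the Grothendieck group of admissible representations of $G_x$
\begin{equation}\label{E:main}
\Res^G_{G_x}\pi=\sum_\delta c_\delta(\pi)\,\tau_x(\delta).
\end{equation}
\item Suppose $\mathrm{char}\,F=0$. The Kirillov orbits of the irreducible components of $\tau_x(\delta)$ lie within a bounded distance of $\orb_\delta$, and
$$\dim\tau_x(\delta)^{G_{x,n}}=O(q^{n\dim(\orb_\delta)/2}).$$
\item Suppose $\mathrm{char}\,F=0$ and $\pi$ is irreducible. Then $c_\delta(\pi)=0$ unless $\orb_\delta$ lies in the wave front set of $\pi$. If $\orb_\delta\in\WF(\pi)$, then $c_\delta(\pi)$ is the multiplicity of $\rho$ in $\Wh_X(\pi)$. In particular, for fixed such $(X,z)$ we have $\sum_\rho c_\delta(\pi)\dim\rho=c_{G\cdot X}(\pi)$.
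\end{enumerate}
\end{theorem}

At a given point $x$ some of the $\tau_x(\delta)$ are zero. However, every orbit of $\WF(\pi)$ contributes at every $x$, and its contribution attains the exponent in (b) (Proposition~\ref{P:sharp}). If the depth is bounded, the signs in \eqref{E:main} can be removed.

\begin{theorem}\label{T:positive}
Let $G$ be as above and $r\geq0$. There are a finite set $\Delta$ of orbit data and admissible representations $\tau'_x(\delta)$ of $G_x$, for $\delta\in\Delta$, such that
$$
\Res^G_{G_x}\pi\cong\bigoplus_{\delta\in\Delta}m_\delta(\pi)\,\tau'_x(\delta)
$$
for every $x$ and every $\pi$ of finite length and depth at most $r$. The integers $m_\delta(\pi)\geq0$ are independent of $x$, and $m_\delta(\pi)$ is at most the multiplicity of $\rho$ in $\Wh_X(\pi)$. Parts (b) and (c) of Theorem~\ref{T:main} hold for $\tau'_x(\delta)$ and $m_\delta(\pi)$, where $m_\delta(\pi)=0$ for $\delta\notin\Delta$.
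\end{theorem}

Expansions on a sufficiently small subgroup were proved by Henniart and Vign\'eras for the inner forms of $\GL(n)$ \cite{HV1} and for $\SL(2)$ \cite{HV2}, over more general coefficient fields. On the full group $G_x$, the expansions known to us concern groups of type $A_1$ and rest on explicit lists of components. They go back to Casselman's theorem for $\GL(2)$ \cite{Ca}. Nevins \cite{Ne} showed for $\SL(2)$ that the components of depth greater than $2r$ are exactly those of her representations $\tau_x(\orb,\zeta)$, where $\zeta$ is the central character. Karaganis and Nevins \cite{KN} treat the depth-zero supercuspidal representations of $\SL(2)$ for $p=2$, and Tiwari \cite{Ti1,Ti2} treats unramified $\mathrm U(1,1)$. For $\SL(2)$ and $p\neq2$, our $\rho$ is $\zeta$, and our $\tau_x(\delta)$ is $\tau_x(\orb,\zeta)$ with finitely many components removed (Section~\ref{SS:sl2}). Theorem~\ref{T:main} is also a $p$-adic counterpart of the description of the $K$-types of a representation of a real group by nilpotent orbits and isotropy representations, due to Vogan \cite{Vo} and Adams--Vogan \cite{AV}.

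The proof uses no classification of representations of $G$ or of $G_x$. A character of $G_{y,s}/G_{y,s+}$ occurring in $\pi$ above its depth is degenerate, and has a best direction in which to move $y$ so as to lower $s$. We follow this direction while keeping track of the action of the whole stabilizer. Along the way, terms split off whose directions are longer. After a long straight run, the only information that matters is a finite-dimensional piece of a generalized Whittaker model. We make every final run long by stopping the directions of different lengths at widely separated levels.

Several ingredients are borrowed. Lowering the level of a degenerate type by moving in the building is the method of Moy--Prasad \cite{MP1}, Waldspurger \cite{Wa} and DeBacker \cite{DB}; see \cite{CO,Ts} for recent work on the multiplicities of such types. The choice of a shortest direction imitates Kempf \cite{Ke}. The approximation of Whittaker models by eigenspaces of compact open subgroups comes from Rodier and M\oe glin--Waldspurger \cite{MW}, and a related deformation through critical values appears in \cite{GGS}.

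Some questions are left open. Our $\tau_x(\delta)$ depends on choices, which alter it by terms attached to smaller orbits (Propositions~\ref{P:change} and~\ref{P:closure}). We do not decompose it into irreducibles. We also make no attempt to optimize the stopping levels, so our results say nothing about the exact depth $r+$ in the theorem of \cite{Ne}.

Section~\ref{S:notation} fixes notation and states the results we quote. Section~\ref{S:descent} proves the descent formula, and Section~\ref{S:axis} relates it to nilpotent orbits. In Section~\ref{S:tau} we construct the $\tau_x(\delta)$ and prove the two expansions. Parts (b) and (c) are proved in Section~\ref{S:size}, and Section~\ref{S:app} contains two applications.

\section{Notation and background}\label{S:notation}

The field $F$ has uniformizer $\varpi$ and residue field of cardinality $q$ and characteristic $p$. Fix an additive character $\psi$ of $F$ whose conductor is the maximal ideal. We identify algebraic $F$-groups with their groups of $F$-points, and write $\g$ for the Lie algebra of $G$. All representations are smooth and complex. Induction is not normalized.

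\subsection{The building and the Moy--Prasad filtration}

Let $\buil$ be the enlarged building of $G$ and $G_y$ the stabilizer of $y\in\buil$, a compact open subgroup. Fix a rational inner product on the cocharacters of a maximal torus that is invariant under the Weyl and Galois groups. It makes $\buil$ a CAT(0) space. Any two facets lie in an apartment, and apartments are convex.

Let $\apart$ be the apartment of a maximal split torus $S$. Each affine root $\phi$ has a root subgroup $U_\phi$. If $t>0$ is a jump of the Moy--Prasad filtration of the centralizer of $S$, we treat the constant function $\phi=t$ like an affine root, with $U_\phi$ the corresponding filtration subgroup.

A vector $v\in X_*(S)\otimes\mathbb R$ gives each $\phi$ a \emph{weight} $\wt(\phi)=\phi(y+v)-\phi(y)$. We shall constantly use the identity
\begin{equation}\label{E:move}
\phi(y-tv)-(s-t)=\phi(y)-s+t\,(1-\wt(\phi)).
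\end{equation}
The vector $v$ also defines a grading $\g=\bigoplus\g(j)$, a Levi subgroup $L$ with Lie algebra $\g(0)$, and unipotent subgroups $\bar N$, $N$, $N_{\geq1}$ and $N_{>1}$, corresponding to the weights $<0$, $>0$, $\geq1$ and $>1$. We identify $N_{\geq1}/N_{>1}$ with $\g(1)$, equivariantly for $L$. For $Z\in\g^*=\bigoplus\g(j)^*$ we write $Z_j$, $Z_{>0}$, and so on, for its components.

The following facts are standard; see \cite[\S\S6.4, 7.1, 7.4]{BT} and \cite{MP1,MP2,KP}. Let $y\in\apart$.
\begin{enumerate}[(B1)]
\item For $s>0$, the group $G_{y,s}$ is generated by the $U_\phi$ with $\phi(y)\geq s$, and is the product, in any order, of the largest of these for each gradient. The same holds for $G_{y,s+}$, $s\geq0$, with $\phi(y)>s$. The intersection of two such groups, or of one of them with $L$ or with one of the unipotent subgroups above, is generated by the $U_\phi$ satisfying both conditions.
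\item For $s>0$, the finite abelian group $G_{y,s}/G_{y,s+}$ is centralized by $G_{y,0+}$. It is the direct sum of the images of the $U_\phi$ with $\phi(y)=s$, and each image is a quotient of $U_\phi$ that depends only on $\phi$.
\item For $t>0$, the pointwise fixer of $[y,y-tv]$ is transitive on the apartments containing this segment. It is the product, in any order, of $\bar N\cap G_y$, $N\cap G_{y-tv}$ and $L\cap G_y$. The groups $\bar N\cap G_y$ and $N\cap G_y$ are generated by their subgroups $U_\phi$ with $\phi(y)\geq0$.
\end{enumerate}
A representation $V$ of $G$ has \emph{depth at most $r$} if $V=\sum_yV^{G_{y,r+}}$. A representation of finite length is admissible and has this property for some $r$.

\subsection{Restrictions on the characteristic}\label{SS:char}

Except in Section~\ref{S:descent}, where $F$ is arbitrary, we assume that $\mathrm{char}\,F$ is zero or very good for $G$. Then $\g^*\cong\g$, and the theory of associated cocharacters is available; in characteristic zero these are the cocharacters given by $\mathfrak{sl}_2$-triples. Call $(X,v)$ a \emph{graded nilpotent element} if $X\in\g^*$ is nilpotent and $-2v$ is an $F$-cocharacter associated with $X$. We use the following facts; see \cite[\S5]{Ja} and \cite{Mc}.
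\begin{enumerate}[(N1)]
\item If $(X,v)$ is a graded nilpotent element, then the weights of $v$ lie in $\frac12\mathbb Z$, $X\in\g(1)^*$, and $Y\mapsto\mathrm{ad}^*(Y)X$ maps $\g(1-j)$ onto $\g(j)^*$ for every $j>0$. The length $|v|$ depends only on the orbit of $X$. As associated cocharacters are optimal, $v$ is orthogonal to every cocharacter that commutes with it and fixes $X$.
\item If a split torus normalizes the line through a nonzero nilpotent $X\in\g^*$, then there is a graded nilpotent element $(X,v)$ with $v$ commuting with this torus. (A maximal $F$-torus of the stabilizer of the line has a unique cocharacter associated with $X$, which is therefore defined over $F$.)
\end{enumerate}

\subsection{Whittaker models and the local character expansion}

Let $(X,v)$ be a graded nilpotent element and $R$ the stabilizer of $X$ in $L$. Then $\psi_X=\psi\circ X$ is a character of $N_{\geq1}/N_{>1}$. By (N1), $X([\cdot,\cdot])$ is a symplectic form on $\g(\frac12)$. Let $\widetilde R$ be the pullback to $R$ of the metaplectic double cover, and $\omega_X$ the Heisenberg--Weil representation of $\widetilde R\ltimes N$. By the Stone--von Neumann theorem \cite[Ch.~2]{MVW}, for any open subgroup $R'$ of $R$, the functor $\rho\mapsto\rho\otimes\omega_X$ is an equivalence from genuine representations of $\widetilde R'$ to representations of $R'N$ on which $N_{\geq1}$ acts by $\psi_X$. The \emph{generalized Whittaker model} of a representation $V$ of $G$ is the genuine representation
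$$
\Wh_X(V)=\Hom_N(\omega_X,V_{N_{\geq1},\psi_X})
$$
of $\widetilde R$. For $X=0$ we identify it with $V$.

Suppose $\mathrm{char}\,F=0$. Each nilpotent orbit $\orb$ carries an invariant Radon measure $\mu_\orb$ \cite{RR}, and $\mu_\orb(\varpi^{-2}A)=q^{\dim\orb}\mu_\orb(A)$. For irreducible $\pi$, the local character expansion is the equality of distributions near $0\in\g$
\begin{equation}\label{E:LCE}
\Theta_\pi(\exp Y)=\sum_\orb c_\orb(\pi)\int\psi(\langle Z,Y\rangle)\,d\mu_\orb(Z).
\end{equation}
The set $\WF(\pi)$ consists of the orbits with $c_\orb(\pi)\neq0$ that are maximal for the closure order in the $p$-adic topology. The \emph{wave front set} is the union of their closures. We normalize the measures as in \cite{MW}.

\begin{theorem}[M\oe glin--Waldspurger \cite{MW}; Varma \cite{Va} for $p=2$]\label{T:MW}
Let $\mathrm{char}\,F=0$ and let $\pi$ be irreducible. Then $\Wh_X(\pi)=0$ unless $X$ lies in the wave front set of $\pi$. If $X\in\orb\in\WF(\pi)$, then $\dim\Wh_X(\pi)=c_\orb(\pi)$.
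\end{theorem}

\section{Degenerate types and their descent}\label{S:descent}

\subsection{The direction of a degenerate type}

A \emph{type} of \emph{level} $s>0$ is a triple $\bc=(y,s,\xi)$, where $y\in\buil$ and $\xi$ is a character of $G_{y,s}/G_{y,s+}$. Its stabilizer $G_\bc$ lies between $G_{y,0+}$ and $G_y$. If $G_{y,s}$ acts on a space $E$, we write $E^\bc$ for the $\xi$-eigenspace. Given an apartment through $y$ and a vector $v$, by ``$\xi$ in weight $j$'' we mean the restrictions of $\xi$ to the $U_\phi$ with $\phi(y)\geq s$ and $\wt(\phi)=j$.

We regard $v$ as the germ of the path $t\mapsto y-tv$, $t\geq0$. We say that $v$ \emph{descends} $\bc$ if $\xi$ is trivial on $G_{y-tv,(s-t)+}$ for small $t>0$. This depends only on the germ. By \eqref{E:move}, it means that $\xi$ is trivial in all weights $<1$. The type is \emph{degenerate} if some germ descends it.

In a given apartment, the vectors descending $\bc$ form a closed convex set $\{v\mid\alpha(v)\geq1\text{ for all }\alpha\in\Sigma\}$, where $\Sigma$ is a set of gradients. There are finitely many possible $\Sigma$, and any two germs at $y$ lie in one apartment. Hence a degenerate type has a unique shortest descending germ. We call it the \emph{direction} of $\bc$, and call its length the \emph{speed} $\nu(\bc)$. The direction is fixed by $G_\bc$, and in any apartment it belongs to a fixed finite set of rational vectors. Let
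$$0=\nu_0<\nu_1<\dots<\nu_k$$
be the possible speeds. The speed is zero exactly when $\xi$ is trivial.

\begin{lemma}\label{L:far}
Let $0\leq s'<s$ and $y'\in\buil$. If $\xi$ is trivial on $G_{y,s}\cap G_{y',s'+}$, then $\bc$ is degenerate and $d(y,y')\geq(s-s')\nu(\bc)$. In particular, if $V$ has depth at most $r<s$ and $V^\bc\neq0$, then $\bc$ is degenerate.
\end{lemma}

\begin{proof}
In an apartment containing $y$ and $y'$, write $y'=y-(s-s')v$. By \eqref{E:move}, each $U_\phi\subset G_{y,s}$ of weight $<1$ lies in $G_{y',s'+}$. So $v$ descends $\bc$. If $V^\bc\neq0$, then the projection onto $V^\bc$ is nonzero on some $V^{G_{y',r+}}$, which forces $\xi$ to be trivial on $G_{y,s}\cap G_{y',r+}$.
\end{proof}

\subsection{Successors and axes}

Let $\bc=(y,s,\xi)$ be degenerate, with direction $v$. A \emph{successor} of $\bc$ is a degenerate type $\bc'=(y',s',\xi')$ with $s'<s$ such that $y'=y-(s-s')v$ in some apartment containing the germ $v$, and $\xi=\xi'$ on $G_{y,s}\cap G_{y',s'}$. By (B1) and \eqref{E:move}, the last condition says that
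\begin{equation}\label{E:succ}
\text{$\xi'$ is trivial in weights $>1$ and agrees with $\xi$ in weight $1$.}
\end{equation}

\begin{lemma}\label{L:speed}
If $\bc'$ is a successor of $\bc$, then $\nu(\bc')\geq\nu(\bc)$. If equality holds, the direction of $\bc'$ prolongs the geodesic $[y,y']$.
\end{lemma}

\begin{proof}
Let $v'$ be the direction of $\bc'$, and put $y''=y'-\epsilon v'$ with $\epsilon>0$ small. The group $G_{y'',(s'-\epsilon)+}$ lies in $\ker\xi'$, so $\xi$ is trivial on its intersection with $G_{y,s}$. By Lemma~\ref{L:far} and the triangle inequality,
$$(s-s'+\epsilon)\nu(\bc)\leq d(y,y'')\leq(s-s')\nu(\bc)+\epsilon\,\nu(\bc').$$
Both assertions follow.
\end{proof}

For $0<a<s$, let $\Str(\bc,a)$ be the set of successors of level $a$ and speed $\nu(\bc)$. Let $\Turn(\bc,a)$ be the set of successors of level at least $a$ and speed greater than $\nu(\bc)$.

Suppose $\nu(\bc)>0$, and choose an apartment $\apart$ containing the germ $v$. Put $z=y-sv$ and $y_u=z+uv$. By (B2), for each $u>0$ there is a unique type
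$$\bc_u=(y_u,u,\xi_u)$$
such that $\xi_u$ agrees with $\xi$ in weight $1$ and is trivial in all other weights. (The type $\bc_s$ need not equal $\bc$.) The image $\Lambda$ of $N_{\geq1}\cap G_{y_u,u}$ in $\g(1)$ is independent of $u$, and so is the character $\eta$ of $\Lambda$ defined by $\xi_u$. We call $(v,z,\eta)$, with $v$ viewed as a rational cocharacter, an \emph{axis} of $\bc$.

Triviality of $\xi_u$ outside weight $1$ means triviality on $G_{y_{u'},u'+}$ for all $u'$ near $u$. It therefore holds in every apartment of $L$ through $z$, and the types $\bc_u$ depend only on the axis. When $\nu(\bc)=0$ we put $z=y_u=y$ and $\bc_u=(y,u,\triv)$.

\begin{lemma}\label{L:axis}
Let $\nu(\bc)>0$.
\begin{enumerate}[(a)]
\item Every $\bc_u$ has direction $v$.
\item $\Str(\bc,a)$ is the orbit of $\bc_a$ under $N\cap G_{y,0+}$.
\item Any two axes of $\bc$ are conjugate under $G$.
\end{enumerate}
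\end{lemma}

\begin{proof}
(a) The vector $v$ descends $\bc_u$, so for $u<s$ we apply Lemma~\ref{L:speed}. Now let $u\geq s>a$ and let $w$ be the direction of $\bc_u$. Take an apartment containing the germ $w$ and the point $z$, hence the segment $[z,y_u]$. The characters $\xi_a$ and $\xi_u$ agree where both are defined, and $v$ descends $\bc_a$. So in this apartment too, $\xi_a$ is trivial outside weight $1$ and agrees with $\xi_u$ in weight $1$. Therefore $w$, translated to $y_a$, descends $\bc_a$. This gives $|w|\geq|v|$, so $w=v$.

(b) Let $\bc'\in\Str(\bc,a)$. By Lemma~\ref{L:speed}, the segment $[y,y']$ and the direction of $\bc'$ lie in one apartment. By (B3) this apartment is $n\bar nl\apart$, where $n\in N\cap G_{y,0+}$ and $\bar nl$ fixes $[z,y]$. Then $n^{-1}\bc'$ is a successor of $\bc$ at $y_a$ with direction $v$. By \eqref{E:succ} it is $\bc_a$.

(c) For small $\epsilon>0$, the character $\xi_{s-\epsilon}$ is a restriction of $\xi$, and together with $v$ it determines $\eta$. By (B3), another apartment containing the germ $v$ has the form $\bar nnl\apart$, with $l\in L\cap G_y$ and $\bar n,n\in G_{y_{s-\epsilon},0+}$ for small $\epsilon$. The apartment $l\apart$ gives the same axis as $\apart$. As $\bar nn$ fixes $\bc_{s-\epsilon}$, it carries this axis to the other one.
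\end{proof}

\subsection{The descent formula}

A \emph{family} $M$ on a $G$-stable set of degenerate types assigns to each $\bc$, equivariantly for $G$, a finite-dimensional representation $M(\bc)$ of $G_\bc$ such that $M(\bc)^\bc=M(\bc)$. It is determined by its values on a set of orbit representatives. For $\bc$ of level greater than $a$, put
$$
\sS_aM(\bc)=\Bigl(\bigoplus_{\bc'\in\Str(\bc,a)}M(\bc')\Bigr)^{\bc},\qquad
\sT_aM(\bc)=\Bigl(\bigoplus_{\bc'\in\Turn(\bc,a)}M(\bc')\Bigr)^{\bc}.
$$
Here $G_\bc$ acts on the direct sums by permuting the summands. The sums are finite, as the proof of Proposition~\ref{P:descent} shows.

\begin{lemma}\label{L:trans}
Let $0<a<b<s$. The set of successors of $\bc$ of level less than $b$ is the disjoint union of the sets of successors of the types in $\Str(\bc,b)$. With this identification,
$$
\sS_aM(\bc)=\sS_b\sS_aM(\bc),\qquad \sT_aM(\bc)=\sT_bM(\bc)\oplus\sS_b\sT_aM(\bc).
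$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L:speed} and \eqref{E:succ}, a successor of an element of $\Str(\bc,b)$ is a successor of $\bc$. Conversely, let $\bc'=(y',s',\xi')$ be a successor of $\bc$ with $s'<b$, and work in an apartment containing $[y,y']$. Then $\bc'$ is a successor of $\bc_b$. Separating the weights $\leq1$ from those $>1$ gives
\begin{equation}\label{E:factor}
G_{y_b,b}=(G_{y_b,b}\cap G_{y',s'})\,(N_{>1}\cap G_{y_b,b}),\qquad N_{>1}\cap G_{y_b,b}\subset G_{y,s+}.
\end{equation}
So $\bc_b$ is the only element of $\Str(\bc,b)$ having $\bc'$ as a successor.

Let $f$ be a $\xi$-eigenvector in one of the two direct sums, and let $f^b$ be the sum of its components at the successors of $\bc_b$. It remains to show that $f^b$ is a $\xi_b$-eigenvector. Let $g\in G_{y_b,b}$, fix a successor $\bc'$ of $\bc_b$, and write $g=g'g''$ as in \eqref{E:factor}. The element $g''$ fixes $f$ and $\bc_b$, hence $f^b$, and $\xi_b(g'')=1$. The element $g'$ fixes $\bc'$ and acts on $M(\bc')$ by $\xi'(g')=\xi_b(g')$. So $gf^b$ and $\xi_b(g)f^b$ have the same component at $\bc'$.
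\end{proof}

\begin{proposition}\label{P:descent}
Let $V$ be an admissible representation of $G$ of depth at most $r$, and let $M_V(\bc)=V^\bc$. If $\bc$ is degenerate of level $s$ and $r<a<s$, then summation of components is an isomorphism of $G_\bc$-representations
$$\sS_aM_V(\bc)\oplus\sT_aM_V(\bc)\longrightarrow V^\bc.$$
\end{proposition}

\begin{proof}
Subdivide $[a,s]$ into finitely many intervals so that none of the functions $u\mapsto\phi(y_u)$ and $u\mapsto\phi(y_u)-u$ has an isolated zero in the interior of an interval. We argue by induction on the number of intervals.

Suppose there is only one. Then $[y,y_a]$ lies in the closure of the facet containing the germ $v$, hence in every apartment containing that germ. For $a<u<s$, the group $G_{y_u,u}$ equals $J=G_{y,s}\cap G_{y_a,a}$, so the only successor of level $u$ is $\bc_u$. Thus $\Str(\bc,a)\cup\Turn(\bc,a)$ consists of the degenerate types $(y_a,a,\xi')$ with $\xi'|_J=\xi|_J$. Moreover $G_{y_a,a+}\subset G_{y_u,u+}\subset J\cap\ker\xi$. By Lemma~\ref{L:far}, the $\xi|_J$-eigenspace of $V$ is therefore the direct sum of the $V^{\bc'}$ over this set. Taking $\xi$-eigenvectors gives the claim.

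In general, let $[b,s]$ be the top interval. Apply the first case to $\bc$ and $b$. The elements of $\Str(\bc,b)$ are conjugate to $\bc_b$, so the induction hypothesis applies to each of them and $a$. Lemma~\ref{L:trans} finishes the proof.
\end{proof}

\section{Axes and nilpotent orbits}\label{S:axis}

Throughout this section we fix an axis $(v,z,\eta)$ of positive speed. Its stabilizer $L_\eta$ is a compact open subgroup of $L$. Let $\Xi$ be the compact open set of those $X\in\g(1)^*$ such that $\psi_X$ extends $\eta$.

\subsection{The nilpotent elements on an axis}

\begin{proposition}\label{P:JM}
For every $X\in\Xi$, the pair $(X,v)$ is a graded nilpotent element.
\end{proposition}

\begin{proof}
The element $X$ is nonzero of weight $-1$ for $v$, hence nilpotent. By (N2) there is a graded nilpotent element $(X,v')$ with $v'$ commuting with $v$. The rational cocharacter $\mu=v-v'$ fixes $X$, so $\mu\perp v'$ by (N1). It suffices to prove that $\mu\perp v$.

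Let $l\in L$ fix $X$. The character $\psi_X$ is trivial on $N_{\geq1}\cap G_{z,0+}$, hence on $N_{\geq1}\cap G_{lz,0+}$. In an apartment of $L$ containing $z$ and $lz$, the character $\xi_s$ equals $\psi_X$ in weight $1$ and is trivial in the other weights. So $\xi_s$ is trivial on $G_{y_s,s}\cap G_{lz,0+}$. Lemmas~\ref{L:far} and~\ref{L:axis}(a) give
$$d(z+sv,lz)\geq s|v|\qquad\text{for all }s>0.$$
Choose $e>0$ such that $e\mu$ is a cocharacter, and take $l=(e\mu)(\varpi^n)$. Replacing $z$ by a point in an apartment of $L$ whose torus contains $\mu$ changes the left side by a bounded amount. Hence $|sv+ne\mu|\geq s|v|-C$ for all $s>0$ and $n\in\mathbb Z$, with $C$ constant. Dividing by $s$ and letting $s\to\infty$, we get $|v+t\mu|\geq|v|$ for every real $t$. Thus $\mu\perp v$.
\end{proof}

In particular the weights of $v$ are half-integers. By (N1) with $j=1$, the orbits of $L_\eta$ on $\Xi$ are open, hence finite in number. The stabilizer of $X$ in $L_\eta$ is $R_z=R\cap G_z$. A \emph{datum on the axis} is a quadruple $\delta=(X,v,z,\rho)$, taken up to $L_\eta$-conjugacy, where $X\in\Xi$ and $\rho$ is an irreducible genuine representation of $\widetilde R_z$. Put
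$$Q=L_\eta N/N_{>1},\qquad I(\delta)=\Ind_{R_zN}^{L_\eta N}(\rho\otimes\omega_X).$$

Consider the category of representations of $Q$ on which $\Lambda$ acts by $\eta$. By Fourier transform on the normal subgroup $\g(1)$, its objects are the $Q$-equivariant sheaves on $\Xi$ whose fibre at each $X$ is $\psi_X$-isotypic. Mackey theory \cite[2.23]{BZ} and the Stone--von Neumann theorem identify it with the product, over $X\in L_\eta\backslash\Xi$, of the categories of genuine representations of the compact groups $\widetilde R_z$. So \emph{this category is semisimple, and its simple objects are the pairwise inequivalent $I(\delta)$.} If $V$ is a representation of $G$, the multiplicity of $I(\delta)$ in the $\eta$-eigenspace of $V_{N_{>1}}$ equals that of $\rho$ in $\Wh_X(V)$.

\subsection{Induction along an axis}

Put $P_u=L_\eta(N\cap G_{y_u,0+})$, a subgroup of $G_{\bc_u}$, and let $Q_u$ be its image in $Q$. The $Q_u$ are compact open subgroups that increase to $Q$. For a representation $E$ of $P_u$, let $E^\flat$ be the representation of $Q_u$ on the vectors fixed by $N_{>1}\cap P_u$.

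Let $\bc=(y,s,\xi)$ be a degenerate type having our axis, let $a<s$, and put $D=G_\bc\cap G_{\bc_a}$. For a representation $E$ of $D$ define
$$\Phi_{\bc,a}(E)=\bigl(\Ind_D^{G_\bc}E\bigr)^{\bc}.$$
By Lemma~\ref{L:axis}(b), we have $\sS_aM(\bc)\cong\Phi_{\bc,a}(M(\bc_a))$.

\begin{lemma}\label{L:flat}
In both parts, $G_{y_a,a}$ is assumed to act on $E$ by $\xi_a$.
\begin{enumerate}[(a)]
\item If $s>3a$, then $D\subset P_aG_{y_a,a}$, and $\Phi_{\bc,a}(E)=\Phi_{\bc,a}(E^\flat)$ for every representation $E$ of $P_aG_{y_a,a}$. Thus $\Phi_{\bc,a}(E)$ depends only on the representation $E^\flat$ of $Q_a$.
\item If $\bc=\bc_s$, then $P_a\subset D$, and for every representation $E$ of $DG_{y_a,a}$ we have
$$\Phi_{\bc,a}(E)^\flat=\bigl(\Ind_{P_a}^{P_s}E\bigr)^\flat=\Ind_{Q_a}^{Q_s}E^\flat.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An element of $D$ fixes $[y,y_{a-\epsilon}]$ for some $\epsilon>0$. By (B3) it lies in $(\bar N\cap G_y)(N\cap G_{y_a,0+})(L\cap G_z)$. If $\phi$ has weight $\leq-\frac12$ and $\phi(y)\geq0$, then $\phi(y_a)\geq(s-a)/2>a$. So the first factor lies in $G_{y_a,a+}$. The first two factors fix $\bc_a$, so the component in $L$ lies in $L_\eta$. This proves the inclusion.

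If $\phi$ has weight $\geq\frac32$ and $\phi(y_a)>0$, then $\phi(y)>\frac32(s-a)>s$. So $N_{>1}\cap P_a\subset D\cap G_{y,s+}$. Since $G_{y,s+}$ is normal in $G_\bc$ and acts trivially on $\Phi_{\bc,a}(E)$, the functions in this space take their values in $E^\flat$.

(b) We have $G_\bc=DP_s$ by Lemma~\ref{L:axis}(b). An element of $N$ fixing $\bc_a$ fixes some $y_{a-\epsilon}$, so $D\cap P_s=P_a$. Hence $\Ind_D^{G_\bc}E$ restricts to $\Ind_{P_a}^{P_s}E$. It remains to show that a function $f$ in this space that is fixed by $N_{>1}\cap P_s$ is a $\xi$-eigenvector. Let $g\in G_{y,s}$ and $\gamma\in P_s$. By (B1) we can write $\gamma g\gamma^{-1}=g'g''$, with $g'\in G_{y,s}\cap G_{y_a,a}$ and $g''\in N_{>1}\cap G_{y,s}$. Then $\xi(g'')=1$, and
$$f(\gamma g)=\xi_a(g')f(g''\gamma)=\xi(g')f(\gamma)=\xi(g)f(\gamma).\qedhere$$
\end{proof}

Fix $a>0$. There are finitely many irreducible representations $\sigma$ of $G_{\bc_a}$ with $\sigma^{\bc_a}=\sigma$. Each $\cind_{Q_a}^Q\sigma^\flat$ is finitely generated, hence a finite sum of representations $I(\delta)$. Let $\Delta_a$ be the finite set of data $\delta$ that occur in this way. For a family $M$ put
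\begin{equation}\label{E:mult}
m^a_\delta(M)=\text{the multiplicity of $I(\delta)$ in }\cind_{Q_a}^QM(\bc_a)^\flat.
\end{equation}

The sets $\Delta_a$ increase with $a$, by Lemma~\ref{L:flat}(b). Every datum $\delta$ on the axis lies in one of them. Indeed, for large $a$ the group $P_a\cap G_{y_a,a}$ acts by $\xi_a$ on a given nonzero vector of $I(\delta)$, because its factors of weight $0$ and $\frac12$ shrink to the identity. The span of the $P_a$-orbit of this vector extends to $P_aG_{y_a,a}$, and some component $\sigma$ of its induction to $G_{\bc_a}$ satisfies $\Hom_{Q_a}(\sigma^\flat,I(\delta))\neq0$.

\begin{proposition}\label{P:key}
For all sufficiently large $b>a$ there are families $J_\delta$, for $\delta\in\Delta_a$, supported on the $G$-orbit of $\bc_b$, with the following properties.
\begin{enumerate}[(a)]
\item $\cind_{Q_b}^QJ_\delta(\bc_b)^\flat\cong I(\delta)$.
\item For every family $M$ and every degenerate type $\bc$ of level greater than $3b$ having this axis,
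$$\sS_aM(\bc)\cong\bigoplus_{\delta\in\Delta_a}m^a_\delta(M)\;\sS_bJ_\delta(\bc).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E_0=\bigoplus_\sigma\sigma^\flat$. As $h$ grows, the spaces
$$\End_{Q_h}(\Ind_{Q_a}^{Q_h}E_0)=\Hom_{Q_a}(E_0,\Ind_{Q_a}^{Q_h}E_0)$$
increase to the finite-dimensional space $\End_Q(\cind_{Q_a}^QE_0)$. Fix any $h>a$ so large that the two are equal. Then $\cind_{Q_h}^Q$ takes the inequivalent irreducible components of $\Ind_{Q_a}^{Q_h}E_0$ to inequivalent irreducible representations. Let $I_h(\delta)$ be the component that is taken to $I(\delta)$. For every $M$ we get
\begin{equation}\label{E:stable}
\Ind_{Q_a}^{Q_h}M(\bc_a)^\flat\cong\bigoplus_{\delta\in\Delta_a}m^a_\delta(M)\,I_h(\delta).
\end{equation}
By Lemma~\ref{L:flat}(b), the group $P_h\cap G_{y_h,h}$ acts on $I_h(\delta)$ by $\xi_h$. We extend $I_h(\delta)$ to $P_hG_{y_h,h}$ by means of $\xi_h$. For $b>3h$, Lemma~\ref{L:flat}(a) allows us to define
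\begin{equation}\label{E:seed}
J_\delta(\bc_b)=\Phi_{\bc_b,h}(I_h(\delta)).
\end{equation}
By Lemma~\ref{L:flat}(b), $J_\delta(\bc_b)^\flat=\Ind_{Q_h}^{Q_b}I_h(\delta)$, which gives (a). The same lemma and \eqref{E:stable} give
$$\sS_aM(\bc_b)^\flat\cong\bigoplus_\delta m^a_\delta(M)\,J_\delta(\bc_b)^\flat.$$
Finally $\sS_aM(\bc)\cong\Phi_{\bc,b}(\sS_aM(\bc_b))$ by Lemma~\ref{L:trans}, so (b) follows from Lemma~\ref{L:flat}(a).
\end{proof}

\subsection{Connection with generalized Whittaker models}

\begin{proposition}\label{P:Wh}
Let $V$ be admissible of depth at most $r$, and let $\delta=(X,v,z,\rho)$ be a datum on the axis. For $a>r$, the number $m^a_\delta(M_V)$ is a nondecreasing function of $a$. Its limit is the multiplicity, possibly infinite, of $\rho$ in $\Wh_X(V)$.
\end{proposition}

\begin{proof}
Frobenius reciprocity gives a map $\iota_a\colon\cind_{Q_a}^Q(V^{\bc_a})^\flat\to V_{N_{>1}}$. We show that the $\iota_a$ are injective and that their images increase to the $\eta$-eigenspace. Let $e_s$ denote averaging over $N_{>1}\cap P_s$.

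By Lemma~\ref{L:flat}(b) and Proposition~\ref{P:descent}, summation embeds $\Ind_{Q_a}^{Q_s}(V^{\bc_a})^\flat$ in $(V^{\bc_s})^\flat$ for each $s>a$. Under these embeddings, the inclusion of $\Ind_{Q_a}^{Q_s}$ in $\Ind_{Q_a}^{Q_{s'}}$ is given by $e_{s'}$. A vector has image zero in $V_{N_{>1}}$ exactly when some $e_{s'}$ kills it. So $\iota_a$ is injective, and its image lies in that of $\iota_s$.

Now let the image of $w\in V$ lie in the $\eta$-eigenspace. For large $s$, the vector $w$ is fixed by all $U_\phi\subset G_{y_s,s}$ of weight $<1$. By (B1), its projection $w'$ to $V^{\bc_s}$ is then its average against $\xi_s^{-1}$ over $N_{\geq1}\cap G_{y_s,s}$. So $e_sw'\in(V^{\bc_s})^\flat$ has the same image as $w$.
\end{proof}

\subsection{The zero orbit}\label{SS:zero}

We regard each point $z\in\buil$ as an axis of speed zero. A datum on it is $\delta=(0,0,z,\rho)$, with $\rho$ an irreducible representation of $G_z$. It lies in $\Delta_a$ if $\rho$ is trivial on $G_{z,a}$, and $m^a_\delta(M)$ is the multiplicity of $\rho$ in $M(z,a,\triv)$. With $b=a$ and $J_\delta(z,a,\triv)=\rho$, Propositions~\ref{P:key}(b) and~\ref{P:Wh} hold trivially.

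\section{Representations of \texorpdfstring{$G_x$}{Gx} associated to orbit data}\label{S:tau}

\subsection{A finite set of axes}

Fix a special point $o\in\apart$. For sufficiently divisible $e$, the set $o+\frac1eX_*(S)$ is stable under the normalizer of $S$. Its $G$-saturation $\buil_e$ meets $\apart$ in this set, and is a finite union of $G$-orbits. Choose $e_0$ such that $\buil_{e_0}$ contains a point above the barycentre of every facet of the reduced building. Then every $G_x$ fixes a point of $\buil_{e_0}$. It is therefore enough to prove our theorems for $x\in\buil_{e_0}$, and to define the other $\tau_x(\delta)$ by restriction.

Given integers $e_0,\dots,e_k$, call an axis of speed $\nu_i$ \emph{rational} if its point $z$ lies in $\buil_{e_i}$. Call a degenerate type rational if its axes are. There are finitely many rational axes up to conjugacy: in $\apart$ there are finitely many $v$, finitely many $z$ modulo $S$, and then finitely many $\eta$.

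\begin{lemma}
One can choose $e_1,\dots,e_k$ so that every successor of a rational type is rational.
\end{lemma}

\begin{proof}
A successor of the same speed has a conjugate axis, by Lemma~\ref{L:axis}. Let $\bc'=(y',s',\xi')$ be a successor of greater speed. In an apartment containing $[y,y']$, the vector $v$ does not descend $\bc'$. So there is a $\phi$ of weight $<1$ with $\phi(y')=s'$. As $y'=z+s'v$, this gives $s'=\phi(z)/(1-\wt(\phi))$. The directions are rational and finite in number, and the values $\phi(o)$ have bounded denominators. Thus the denominators of $s'$, of $y'$, and of the point $z'$ of an axis of $\bc'$ are bounded in terms of that of $z$. We may therefore choose $e_1,\dots,e_k$ in turn.
\end{proof}

We fix such a choice.

\begin{definition}\label{D:datum}
An \emph{orbit datum} is a $G$-conjugacy class of data $\delta=(X,v,z,\rho)$ on rational axes. Its \emph{orbit} is $\orb_\delta=G\cdot X$ and its \emph{speed} is $|v|$.
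\end{definition}

\subsection{The construction}

A \emph{system above level $r$} is a family $M$ on the rational types of level greater than $r$ such that
\begin{equation}\label{E:system}
M(\bc)\cong\sS_aM(\bc)\oplus\sT_aM(\bc)
\end{equation}
whenever $a$ lies strictly between $r$ and the level of $\bc$. Let $x\in\buil_{e_0}$. Applied to $\bc=(x,s,\triv)$, \eqref{E:system} shows that the $G_{x,a}$-fixed part of $M(x,s,\triv)$ is $M(x,a,\triv)$. So there is an admissible representation $M_x$ of $G_x$ whose $G_{x,s}$-fixed part is $M(x,s,\triv)$ for every $s>r$. If $V$ is admissible of depth at most $r$, then $M_V$ is a system above level $r$ by Proposition~\ref{P:descent}, and $(M_V)_x=\Res_{G_x}V$.

A \emph{scale} $\ba$ consists of positive numbers $a_i\leq b_i$, for $0\leq i\leq k$, with
$$a_{i-1}>3b_i\qquad(1\leq i\leq k),$$
together with families $J_\delta$ as in Proposition~\ref{P:key} or Section~\ref{SS:zero}, for $(a,b)=(a_i,b_i)$ and each class of rational axes of speed $\nu_i$. In characteristic zero we also take $h$ and $b$ in \eqref{E:seed} as large as is specified before Theorem~\ref{T:bound}. Choosing $a_k,b_k,a_{k-1},\dots$ in this order, we see that scales exist with $a_k$ arbitrarily large.

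Let $\Delta(\ba)$ be the finite set of orbit data $\delta$ that lie in $\Delta_{a_i}$, where $\nu_i$ is the speed of $\delta$. For any orbit datum $\delta$ of speed $\nu_i$ put $m^\ba_\delta=m^{a_i}_\delta$. This vanishes unless $\delta\in\Delta(\ba)$.

\begin{definition}\label{D:tau}
Let $\delta\in\Delta(\ba)$ have speed $\nu_i$. For a rational type $\bc$ of speed $\nu_j$ and level greater than $3b_j$, define by descending induction on $j$
$$
M_\delta(\bc)=\begin{cases}0&\text{if }j>i,\\ \sS_{b_i}J_\delta(\bc)&\text{if }j=i,\\ \sT_{a_j}M_\delta(\bc)&\text{if }j<i.\end{cases}
$$
The last line makes sense because $a_j>3b_{j'}$ for all $j'>j$. By Lemma~\ref{L:trans}, $M_\delta$ is a system above level $3b_0$. We put $\tau_x^\ba(\delta)=(M_\delta)_x$.
\end{definition}

Explicitly, $\tau^\ba_x(0,0,x,\rho)=\rho$, and for $X\neq0$
\begin{equation}\label{E:tau}
\tau_x^\ba(\delta)=\bigoplus_\bc\Ind_{G_\bc}^{G_x}M_\delta(\bc),
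\end{equation}
where $\bc$ runs over the $G_x$-orbits of degenerate types $(x,s,\xi)$ with $s\geq a_0$ and $\xi\neq\triv$.

\subsection{The branching rule}

\begin{theorem}\label{T:system}
Let $M$ be a system above level $r$, and $\ba$ a scale with $a_k>r$. For every rational type $\bc$ of speed $\nu_j$ and level greater than $3b_j$,
$$M(\bc)\cong\bigoplus_{\delta\in\Delta(\ba)}m_\delta^\ba(M)\,M_\delta(\bc).$$
Consequently $M_x\cong\bigoplus_\delta m^\ba_\delta(M)\,\tau^\ba_x(\delta)$ for every $x\in\buil_{e_0}$.
\end{theorem}

\begin{proof}
We use descending induction on $j$, and apply \eqref{E:system} with $a=a_j$. By Proposition~\ref{P:key}(b), $\sS_{a_j}M(\bc)$ is the sum of the terms for which $\delta$ lies on an axis of $\bc$. The other data of speed $\nu_j$ contribute zero by Lemma~\ref{L:axis}, and those of smaller speed contribute zero by definition. The induction hypothesis applies to every element of $\Turn(\bc,a_j)$. It shows that $\sT_{a_j}M(\bc)$ is the sum of the terms of speed greater than $\nu_j$. The last assertion is the case $j=0$.
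\end{proof}

Take $M=M_\pi$, $\Delta=\Delta(\ba)$ and $\tau'_x=\tau^\ba_x$. Together with Proposition~\ref{P:Wh}, this proves Theorem~\ref{T:positive} except for its last sentence.

\subsection{Removing the bound on the depth}

Say that a scale $\ba'$ \emph{lies above} $\ba$ if $a'_k>3b_0$. Then $\Delta(\ba)\subset\Delta(\ba')$.

\begin{proposition}\label{P:change}
Let $\ba'$ lie above $\ba$, and let $M_\delta$ be the system attached to $\delta\in\Delta(\ba)$ and the scale $\ba$. Then
\begin{equation}\label{E:change}
\tau_x^\ba(\delta)\cong\tau_x^{\ba'}(\delta)\oplus\bigoplus_{\delta'\neq\delta}m^{\ba'}_{\delta'}(M_\delta)\,\tau_x^{\ba'}(\delta').
\end{equation}
More precisely, $m^{\ba'}_\delta(M_\delta)=1$, and any other $\delta'$ with $m^{\ba'}_{\delta'}(M_\delta)\neq0$ has smaller speed than $\delta$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{T:system} to $M_\delta$ and $\ba'$. Let $\delta$ have speed $\nu_i$; the case $i=0$ is clear. The system $M_\delta$ vanishes on the types of greater speed, and on those of speed $\nu_i$ whose axes are not conjugate to that of $\delta$. On the axis of $\delta$, Lemma~\ref{L:flat}(b) and Proposition~\ref{P:key}(a) give $\cind_{Q_u}^QM_\delta(\bc_u)^\flat\cong I(\delta)$ for $u=a'_i$.
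\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
For each orbit datum $\delta$ fix a scale $\ba(\delta)$ with $\delta\in\Delta(\ba(\delta))$, and put $\tau_x(\delta)=\tau_x^{\ba(\delta)}(\delta)$. We claim that for every scale $\ba$ and every $\delta\in\Delta(\ba)$ there is a finite expansion
\begin{equation}\label{E:triangular}
\tau_x^\ba(\delta)=\tau_x(\delta)+\sum_{\delta'}n_{\delta'}\,\tau_x(\delta'),
\end{equation}
where the $\delta'$ have smaller speed than $\delta$ and the integers $n_{\delta'}$ are independent of $x$. Choose $\ba'$ above both $\ba$ and $\ba(\delta)$, and subtract the two instances of \eqref{E:change}. This expresses $\tau_x^\ba(\delta)-\tau_x(\delta)$ in terms of the $\tau_x^{\ba'}(\delta')$ of smaller speed, so the claim follows by induction on the speed. Substituting \eqref{E:triangular} into Theorem~\ref{T:system} for $M_\pi$ gives \eqref{E:main}.
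\end{proof}

\section{The case of characteristic zero}\label{S:size}

In this section $\mathrm{char}\,F=0$. We bound the Fourier transform of the character of $\tau^\ba_x(\delta)$ by a smoothing of the invariant measure on $\orb_\delta$, and deduce the remaining assertions.

\subsection{Kirillov densities}

Let $\g_{y,m}$ be the Moy--Prasad lattices, and let $\fa_{y,m}\subset\g^*$ be the annihilator of $\g_{y,m}$ with respect to $\psi$. The lattice $\fa_{y,m}$ grows with $m$. For fixed $m$, its volume is bounded above and below independently of $y$. In an apartment it is graded by any $v$, and
\begin{equation}\label{E:lattice}
\fa_{y,m}\cap\g(j)^*=\fa_{y-tv,\,m-tj}\cap\g(j)^*.
\end{equation}

We use the orbit method in the following form \cite{Ho}, \cite[\S2]{BS}.
\begin{enumerate}
\item[(K)] Let $\mathfrak k\subset\g$ be a lattice on which $\exp$ converges, with $[\mathfrak k,\mathfrak k]\subset p^2\mathfrak k$. For every finite-dimensional representation $E$ of $\exp\mathfrak k$, the function $Y\mapsto\tr E(\exp Y)$ on $p\mathfrak k$ is a combination of additive characters with nonnegative coefficients.
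\end{enumerate}

Fix $c_0$ so large that, for all $y$, (K) applies to $p^{-1}\g_{y,c_0}$ and $\exp(p^{-1}\g_{y,c_0})\subset G_{y,0+}$, and so that for all large $s$
$$\exp\g_{y,s+c_0}\subset G_{y,s+}\subset G_{y,s}\subset\exp\g_{y,s-c_0}.$$
For large $s$, the logarithm is a homomorphism from $\exp\g_{y,s-c_0}$ to $\g/\g_{y,s+c_0}$. These bounds are uniform in $y$, since $G\backslash\buil$ is compact. We take $h$ in \eqref{E:seed} so large that they hold at all the levels used below. For a type $\bc=(y,s,\xi)$, the set
$$[\bc]=\{Z\in\g^*\mid\psi(\langle Z,\log g\rangle)=\xi(g)\text{ for all }g\in G_{y,s}\}$$
is then contained in $\fa_{y,s+c_0}$ and invariant under translation by $\fa_{y,s-c_0}$.

For a finite-dimensional representation $E$ of $G_\bc$, define its \emph{density} $f_E$ on $\g^*$ by
$$\int f_E(Z)\,\psi(\langle Z,Y\rangle)\,dZ=\begin{cases}\tr E(\exp Y)&\text{if }Y\in\g_{y,c_0},\\0&\text{otherwise.}\end{cases}$$
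By (K) we have $f_E\geq0$; its support is what we mean by the union of the Kirillov orbits of the components of $E$. We have $\int f_E=\dim E$ and $\int_{[\bc]}f_E=\dim E^\bc$. Applying this to irreducible components shows that the density of $E^\bc$ is the restriction of $f_E$ to $[\bc]$. Densities of admissible representations of $G_x$ are defined by summation.

\begin{lemma}\label{L:density}
Let $\bc=(y,s,\xi)$ be degenerate, let $\mathcal E$ be $\Str(\bc,a)$ or $\Turn(\bc,a)$, and let $M$ be a family.
\begin{enumerate}[(a)]
\item The sets $[\bc]\cap[\bc']$, for $\bc'\in\mathcal E$, are pairwise disjoint.
\item The density $f$ of $(\bigoplus_{\bc'\in\mathcal E}M(\bc'))^\bc$ satisfies
$$f(Z)\leq C\sum_{\bc'\in\mathcal E}\int_{Z+\fa_{y,c_0}}f_{M(\bc')},$$
where $C$ depends only on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We follow the induction in Proposition~\ref{P:descent}, for the union of the two sets. If there is one interval, the $\xi'$ are distinct characters of one group. For the induction step it suffices to show that $[\bc]\cap[\bc']\subset[\bc_b]$ in the situation of \eqref{E:factor}. By \eqref{E:lattice}, an element $Z$ of this intersection lies in $\fa_{y_b,b+c_0}$. So it defines a character of $G_{y_b,b}$, and this character agrees with $\xi_b$ on both factors of \eqref{E:factor}.

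(b) Consider one $G_\bc$-orbit in $\mathcal E$, with representative $\bc'=(y',s',\xi')$ and stabilizer $D$. Put $\fd=\g_{y,c_0}\cap\g_{y',c_0}$ and $D_0=\exp\fd$. The index $[D:D_0]$ is at most $[G_y:\exp\g_{y,c_0}][G_{y'}:\exp\g_{y',c_0}]$, which is bounded. The representation $\Ind_D^{G_\bc}M(\bc')$ embeds in $\Ind_{D_0}^{G_\bc}M(\bc')$. By the formula for an induced character, the density of the latter at $Z$ is
$$\sum_{g\in G_\bc/D_0}\vol(\fa_{y,c_0})^{-1}\int_{Z+\fa_{y,c_0}}f_{M(g\bc')}.$$
The claim follows because densities are nonnegative.
\end{proof}

\subsection{Two estimates along an axis}

Fix an axis of positive speed. If $Z_{>1}=0$ and $Z_1\in L\cdot\Xi$, then
\begin{equation}\label{E:submersion}
g\mapsto({}^gZ)_{>0}\quad\text{is a submersion at }g=1.
\end{equation}
Indeed, its differential is triangular with respect to the grading, and the diagonal blocks are surjective by (N1). We shall also use the linear map
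$$\theta(Z)=\varpi^2\cdot{}^{(2v)(\varpi)}Z.$$
It preserves each nilpotent orbit, acts on $\g(j)^*$ by $\varpi^{2(1-j)}$, and carries $\fa_{y_u,m}$ to $\fa_{y_{u-2},m-2}$.

\begin{lemma}\label{L:seed}
Let $\delta=(X,v,z,\rho)\in\Delta_a$, and let $h$ in \eqref{E:seed} be sufficiently large. There is an $m_0\geq c_0$ such that, for all sufficiently large $b$, the density of $J_\delta(\bc_b)$ is supported in $\orb_\delta+\fa_{y_b,m_0}$.
\end{lemma}

\begin{proof}
The set $L_\eta\cdot X$ is compact and open in $\g(1)^*$. Take $h$ so large that it is invariant under translation by $\fa_{y_h,c_0}\cap\g(1)^*$. Put $\fd=\g_{y_b,c_0}\cap\g_{y_h,c_0}$. The representation $J_\delta(\bc_b)$ embeds in the one induced from the restriction of $I_h(\delta)$ to $\exp\fd$. So any point of the support is $G_{\bc_b}$-conjugate to some $Z\in[\bc_b]$ such that $\psi\circ Z$ occurs in the function $\tr I_h(\delta)\circ\exp$ on $\fd$.

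By (K), there is no cancellation when this function is restricted to a subgroup of $\fd$. Hence $\psi\circ Z$ is trivial on $\fd\cap\g_{y_h,h+c_0}$. As $I_h(\delta)\subset I(\delta)$, it also agrees on $\fd\cap\g(1)$ with $\psi_{X'}$ for some $X'\in L_\eta\cdot X$. By \eqref{E:lattice}, these facts give
$$Z_{\leq0}\in\fa_{y_b,h+c_0},\qquad Z_{1/2}\in\fa_{y_h,h+c_0},\qquad Z_1\in L_\eta\cdot X.$$
Moreover $Z\in\fa_{y_b,b+c_0}$, so $Z_{>1}$ tends to $0$ uniformly as $b\to\infty$. Thus $Z_{>0}$ approaches a compact subset $\Omega$ of $L\cdot X+\g(\frac12)^*$ that is independent of $b$.

By (N1), every point of $\Omega$ is $Z'_{>0}$ for some $Z'\in LN\cdot X$. By \eqref{E:submersion}, there is then a compact subset $\Omega'$ of $\orb_\delta$ whose image under $Z'\mapsto Z'_{>0}$ is a neighbourhood of $\Omega$. So for large $b$ we have $Z_{>0}=Z'_{>0}$ with $Z'\in\Omega'$. Choose $m_0\geq h+c_0$ with $\Omega'\subset\fa_{z,m_0}$. Then $Z-Z'=Z_{\leq0}-Z'_{\leq0}$ lies in $\fa_{y_b,m_0}$, by \eqref{E:lattice}.
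\end{proof}

\begin{lemma}\label{L:spread}
There is a constant $c_1\geq c_0$, independent of any scale, with the following property. For each $m\geq c_0$ there is a constant $C$ such that
$$\vol(\fb)\,\mu_\orb(Z+\fa_{y',m})\leq C\mu_\orb(Z+\fb),\qquad\text{where }\fb=\fa_{y,m+c_1}\cap\fa_{y',m+c_1},$$
whenever $\orb$ is a nilpotent orbit, $\bc=(y,s,\xi)$ is rational, $\bc'=(y',s',\xi')$ is a successor of $\bc$ with $s'\geq m+2c_1$, and $Z\in[\bc]\cap[\bc']$.
\end{lemma}

\begin{proof}
Put $t=s-s'$. We shall choose a constant $t_0$, and then $c_1$. If $\nu(\bc)=0$ or $t\leq t_0$, then $\fa_{y',m}\subset\fb$ once $c_1$ is large, and the claim is clear. Otherwise take an apartment containing $[y,y']$. It gives a rational axis, which we may assume belongs to a fixed finite set.

By \eqref{E:lattice}, $Z_{>1}\in\fa_{y',s'+c_0-t/2}$. For $t_0\geq4c_0$, this and \eqref{E:succ} imply $Z_1\in\Xi$. Let $Z'\in Z+\fa_{y',m}$, and put $n=\lfloor s'/2\rfloor$. The map $\theta^n$ fixes $\g(1)^*$ and carries the lattices at $y'$ to lattices at a point of the compact segment $[y_0,y_2]$. If $t_0$ and $c_1$ are large, $\theta^nZ'$ lies in any prescribed neighbourhood of a fixed compact set on which \eqref{E:submersion} holds.

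Apply the inverse function theorem uniformly on a compact such neighbourhood, and transport the result back by $\theta^{-n}$. We obtain a constant $c$, depending only on the finite set of axes, such that the following hold for every $u\geq c$ and $\Gamma=\exp\g_{y',u}$.
\begin{enumerate}[(i)]
\item $\Gamma\cdot Z'\subset Z'+\fa_{y',s'-u+c}$.
\item The map $g\mapsto({}^gZ'-Z')_{>0}$ carries the Haar probability measure of $\Gamma$ to that of a lattice containing $(\fa_{y',s'-u-c})_{>0}$.
\end{enumerate}
Require $c_1\geq2c$ and take $u=s'-m-c$. By \eqref{E:lattice}, $(\fa_{y,m})_{>0}\subset(\fa_{y',m})_{>0}$. So the proportion of points $W\in\Gamma\cdot Z'$ with $(W-Z)_{>0}\in\fa_{y,m}$ is at least
$$[(\fa_{y',m+c_1})_{>0}:(\fa_{y,m})_{>0}]^{-1}\geq C^{-1}\vol(\fb).$$
Here we used that $\fb$ agrees with $\fa_{y,m+c_1}$ in weights $>0$, and with $\fa_{y',m+c_1}$ in weights $\leq0$. For the same reason, (i) shows that these points $W$ lie in $Z+\fb$. Since $\mu_\orb$ is $\Gamma$-invariant, summing over the $\Gamma$-orbits in $\orb$ that meet $Z+\fa_{y',m}$ gives the result.
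\end{proof}

\subsection{The size of \texorpdfstring{$\tau_x(\delta)$}{tau}}

We can now state the additional condition on a scale in characteristic zero. For each $i\geq1$, we take $h$ and then $b_i$ so large that Lemma~\ref{L:seed} holds for the finitely many $\delta\in\Delta(\ba)$ of speed $\nu_i$, with $b_i\geq m_0+(k+2)c_1$.

\begin{theorem}\label{T:bound}
Let $\ba$ be a scale and $\delta\in\Delta(\ba)$. There are constants $C$ and $m$ such that
$$f_{M_\delta(\bc)}(Z)\leq C\mu_{\orb_\delta}(Z+\fa_{y,m})$$
for all $Z\in\g^*$ and all $\bc=(y,s,\xi)$ at which $M_\delta$ is defined. In particular, the density of $\tau_x^\ba(\delta)$ is at most $C\mu_{\orb_\delta}(Z+\fa_{x,m})$.
\end{theorem}

\begin{proof}
Put $\orb=\orb_\delta$, and let $\delta$ have speed $\nu_i$. The case $i=0$ is clear. For $i>0$, the density of $J_\delta(\bc_b)$, with $b=b_i$, is bounded and has compact support. By Lemma~\ref{L:seed}, the locally constant function $\mu_\orb(Z+\fa_{y_b,m_0})$ is positive on this support. So the family $J_\delta$ satisfies the estimate with $m=m_0$.

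Definition~\ref{D:tau} builds $M_\delta$ from $J_\delta$ in at most $k+1$ steps, one for each speed, using only types of level at least $b_i$. So it suffices to prove the following. Let $\mathcal E$ and $f$ be as in Lemma~\ref{L:density}, with $\bc$ rational. Suppose the $M(\bc')$, for $\bc'\in\mathcal E$, satisfy the estimate with constants $C$ and $m$, and have level at least $m+2c_1$. Then $f$ satisfies it with $m+c_1$ and a constant depending only on $C$ and $m$.

We may assume $Z\in[\bc]$. Put $A_{\bc'}=(Z+\fa_{y,m+c_1})\cap[\bc']$. This set lies in $[\bc]\cap[\bc']$ and is invariant under the lattice $\fb=\fb_{\bc'}$ of Lemma~\ref{L:spread}. With $C$ changing from line to line, Lemmas~\ref{L:density}(b), \ref{L:spread} and~\ref{L:density}(a) give in turn
\begin{align*}
f(Z)&\leq C\sum_{\bc'}\int_{A_{\bc'}}\mu_\orb(W+\fa_{y',m})\,dW\\
&\leq C\sum_{\bc'}\vol(\fb_{\bc'})^{-1}\int_{A_{\bc'}}\mu_\orb(W+\fb_{\bc'})\,dW
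=C\sum_{\bc'}\mu_\orb(A_{\bc'})\\
&\leq C\mu_\orb(Z+\fa_{y,m+c_1}).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of part (b) of Theorems~\ref{T:main} and~\ref{T:positive}]
By Theorem~\ref{T:bound}, the density $f$ of $\tau^\ba_x(\delta)$ is supported in $\orb_\delta+\fa_{x,m}$. For large $n$,
$$\dim\tau_x^\ba(\delta)^{G_{x,n}}\leq\int_{\fa_{x,n+c_0}}f\leq C\mu_{\orb_\delta}(\fa_{x,n+c_0})=O(q^{n\dim(\orb_\delta)/2}).\qedhere$$
\end{proof}

\subsection{The leading coefficients}

\begin{proposition}\label{P:closure}
If $\delta'\neq\delta$ and $m^{\ba'}_{\delta'}(M_\delta)\neq0$ in \eqref{E:change}, then $\orb_{\delta'}\subset\overline{\orb_\delta}\setminus\orb_\delta$. The same therefore holds for the data $\delta'$ occurring in \eqref{E:triangular}.
\end{proposition}

\begin{proof}
The two orbits differ, since the speeds differ. Let $\delta'=(X',v,z,\rho')$; we may assume $X'\neq0$. We use the notation attached to the axis of $\delta'$. Let $s=2n$ be large. By \eqref{E:system} and Lemma~\ref{L:flat}(b), $I(\delta')$ occurs in $\cind_{Q_s}^QM_\delta(\bc_s)^\flat$. So the character $\psi_{X'}$ of $N_{\geq1}\cap P_s$ occurs in $M_\delta(\bc_s)$. Hence the support of its density contains a point $Z$ with $Z_{\geq1}\in X'+\fa_{y_s,c_0}$.

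By Theorem~\ref{T:bound} there is a $W\in\orb_\delta\cap(Z+\fa_{y_s,m})$, with $m$ independent of $s$. Then
$$\theta^nW\in\orb_\delta\cap\fa_{z,c_0},\qquad(\theta^nW)_{\geq1}\in X'+\fa_{z,m-s}.$$
A limit point as $n\to\infty$ is an element $W'\in\overline{\orb_\delta}$ with $W'_{\geq1}=X'$. Finally $\theta^nW'\to X'$, so $X'\in\overline{\orb_\delta}$.
\end{proof}

\begin{proof}[Proof of part (c) of Theorems~\ref{T:main} and~\ref{T:positive}]
Let $\pi$ be irreducible of depth at most $r<a_k$. By Proposition~\ref{P:Wh} and Theorem~\ref{T:MW}, $m^\ba_\delta(M_\pi)=0$ unless $\orb_\delta$ lies in the wave front set. For $\ba'$ above $\ba$, Theorem~\ref{T:system} gives
$$m^{\ba'}_{\delta'}(M_\pi)=\sum_{\delta\in\Delta(\ba)}m^\ba_\delta(M_\pi)\,m^{\ba'}_{\delta'}(M_\delta).$$
Suppose $\delta'=(X',v',z',\rho')$ and $\orb_{\delta'}\in\WF(\pi)$. By Proposition~\ref{P:closure} and maximality, only $\delta=\delta'$ can contribute. So $m^{\ba'}_{\delta'}(M_\pi)=m^\ba_{\delta'}(M_\pi)$ for every $\ba'$ above $\ba$. By Proposition~\ref{P:Wh}, this number is the multiplicity of $\rho'$ in $\Wh_{X'}(\pi)$.

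By Proposition~\ref{P:closure} again, the substitution \eqref{E:triangular} changes only the coefficients of data whose orbits lie in the wave front set and are not maximal there. So the same assertions hold for the $c_\delta(\pi)$. The formula for $c_{G\cdot X}(\pi)$ follows from Theorem~\ref{T:MW}.
\end{proof}

\begin{proposition}\label{P:sharp}
Let $\pi$ be irreducible and $\orb\in\WF(\pi)$. Let $\tau$ be the sum of the terms with $\orb_\delta=\orb$ in Theorem~\ref{T:main} or Theorem~\ref{T:positive}. Then $q^{-n\dim(\orb)/2}\dim\tau^{G_{x,n}}$ lies between two positive constants for all large $n$.
\end{proposition}

\begin{proof}
Only the lower bound remains to be proved. By maximality, some compact open set $A\subset\g^*$ meets $\orb$ and no other orbit of the wave front set. For large $n$, the set $A_n=\varpi^{-2n}A$ is invariant under translation by any given lattice. So by Theorem~\ref{T:bound}, the densities of the other terms vanish on $A_n$. By \eqref{E:LCE},
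$$\int_{A_n}f_\tau=\int_{A_n}f_\pi=c_\orb(\pi)\,\mu_\orb(A)\,q^{n\dim\orb}$$
for large $n$. There is a constant $c$ with $A_n\subset\fa_{x,2n+c}$ for all $n$, so the left side is at most $\dim\tau^{G_{x,2n+c+c_0}}$.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Whittaker models determine most of the branching rule}

\begin{corollary}
Let $\mathrm{char}\,F=0$, let $\pi_1$ and $\pi_2$ be irreducible, and let $d\geq0$. Suppose that each orbit $G\cdot X$ of dimension greater than $2d$ in either wave front set belongs to $\WF(\pi_1)\cap\WF(\pi_2)$, and that for such $X$ the models $\Wh_X(\pi_1)$ and $\Wh_X(\pi_2)$ are isomorphic on every compact open subgroup of $\widetilde R$. Then there are representations $\tau,\epsilon_1,\epsilon_2$ of $G_x$ such that
$$\Res_{G_x}\pi_i\cong\tau\oplus\epsilon_i,\qquad\dim\epsilon_i^{G_{x,n}}=O(q^{nd}).$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:positive} to both representations with the same $r$. Let $\tau$ be the sum of the terms with $\dim\orb_\delta>2d$; by part (c) it is the same for both. Part (b) bounds the remaining terms.
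\end{proof}

For example, let $G$ be quasi-split with Borel subgroup $B\neq G$. For regular $X$, the group $R$ is the centre and $\dim\Wh_X(\pi_i)\leq1$. So the corollary applies with $d=\dim(G/B)-1$ to any two irreducible representations that have the same central character and are generic for the same Whittaker data. For $\GL(2)$ we have $d=0$, so the $\epsilon_i$ are finite-dimensional, as in \cite{Ca}.

\subsection{The group \texorpdfstring{$\SL(2,F)$}{SL(2,F)}}\label{SS:sl2}

Let $G=\SL(2,F)$ with $p\neq2$, and let $x$ be a vertex. There is one positive speed. On an axis of this speed, $L=S$ is a split torus, $N_{>1}$ is trivial, and $L_\eta=\{\pm1\}S_{0+}$ is transitive on $\Xi$ with stabilizer $\{\pm1\}$. The point $z$ is determined by $(X,v)$. So an orbit datum with $X\neq0$ is a pair $\delta=(\orb,\zeta)$, consisting of a regular nilpotent orbit and a character of the centre.

The nonzero terms of \eqref{E:tau} correspond to the $G_x$-orbits of elements $X\in\orb$ whose depth $-d$ at $x$ satisfies $d\geq a_0$. Take $h$ in \eqref{E:seed} to be an integer. Then $I_h(\delta)$ is induced from the character $\zeta\psi_X$ of $\{\pm1\}S_h(N\cap G_{y_h,0+})$. Since $N_{>1}$ is trivial, Lemma~\ref{L:flat}(b) shows that the functors $\Phi$ are ordinary inductions. The term attached to $X$ is therefore
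$$\Ind_H^{G_x}\zeta\psi_X,\qquad H=\{\pm1\}(\bar N\cap G_x)\,S_h\,(N\cap G_{x,d-h+1}),$$
and has degree $\frac12(q^2-1)q^{d-1}$. Shalika's representation $\mathcal S_x(X,\zeta)$ is irreducible of the same degree, and is induced from a character of another subgroup \cite[\S5]{Ne}. On the pro-$p$ parts of their domains, both characters are given by $g\mapsto\psi(\tr(\dot X(g-1)))$, where $\dot X\in\g$ corresponds to $X$ under the trace form. They therefore agree on the intersection, so the two induced representations intertwine and are isomorphic.

Hence $\tau_x(\delta)$ is Nevins's representation $\tau_x(\orb,\zeta)$ with its finitely many components of depth less than $a_0$ removed. The terms of \eqref{E:main} with $X=0$ are finite-dimensional. On a sufficiently small Moy--Prasad subgroup they become multiples of the trivial representation, and \eqref{E:main} takes the five-term form of \cite[Theorem 1.1]{Ne}.

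\begin{thebibliography}{MVW}

\bibitem[AV]{AV} J.~Adams and D.~Vogan, \emph{Associated varieties for real reductive groups}, Pure Appl. Math. Q. \textbf{17} (2021), 1191--1267.

\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem[BS]{BS} M.~Boyarchenko and M.~Sabitova, \emph{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. \textbf{165} (2008), 67--91.

\bibitem[BT]{BT} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

\bibitem[Ca]{Ca} W.~Casselman, \emph{The restriction of a representation of $GL_2(k)$ to $GL_2(\mathfrak o)$}, Math. Ann. \textbf{206} (1973), 311--318.

\bibitem[CO]{CO} D.~Ciubotaru and E.~Okada, \emph{Local character expansions and asymptotic cones over finite fields}, arXiv:2307.06780.

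\bibitem[DB]{DB} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 391--422.

\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. \textbf{153} (2017), 223--256.

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and P.~J. Sally, Jr., University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[HV1]{HV1} G.~Henniart and M.-F. Vign\'eras, \emph{Representations of $GL_n(D)$ near the identity}, arXiv:2305.06581.

\bibitem[HV2]{HV2} G.~Henniart and M.-F. Vign\'eras, \emph{Representations of $SL_2(F)$}, arXiv:2404.11188.

\bibitem[Ho]{Ho} R.~Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. \textbf{73} (1977), 365--381.

\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Nilpotent orbits in representation theory}, in: Lie theory, Progr. Math. 228, Birkh\"auser, 2004, 1--211.

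\bibitem[KP]{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[KN]{KN} Z.~Karaganis and M.~Nevins, \emph{Branching rules for irreducible depth-zero supercuspidal representations of $\mathrm{SL}(2,F)$, when $F$ has residual characteristic $2$}, arXiv:2509.01843.

\bibitem[Ke]{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. (2) \textbf{108} (1978), 299--316.

\bibitem[Mc]{Mc} G.~McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004), 49--85.

\bibitem[MVW]{MVW} C.~M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem[MW]{MW} C.~M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987), 427--452.

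\bibitem[MP1]{MP1} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[MP2]{MP2} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996), 98--121.

\bibitem[Ne]{Ne} M.~Nevins, \emph{The local character expansion as branching rules: nilpotent cones and the case of $\mathrm{SL}(2)$}, Pacific J. Math. \textbf{329} (2024), 259--301; arXiv:2309.17213.

\bibitem[RR]{RR} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. (2) \textbf{96} (1972), 505--510.

\bibitem[Ti1]{Ti1} E.~Tiwari, \emph{Branching rules for principal series representations of unramified $\mathrm U(1,1)$}, arXiv:2511.06435.

\bibitem[Ti2]{Ti2} E.~Tiwari, \emph{Branching rules for irreducible supercuspidal representations of unramified $\mathrm U(1,1)$}, arXiv:2511.09033.

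\bibitem[Ts]{Ts} C.-C. Tsai, \emph{Local character expansion for mod-$\ell$ representations}, arXiv:2510.20510.

\bibitem[Va]{Va} S.~Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. \textbf{277} (2014), 1027--1048.

\bibitem[Vo]{Vo} D.~Vogan, \emph{Associated varieties and unipotent representations}, in: Harmonic analysis on reductive groups, Progr. Math. 101, Birkh\"auser, 1991, 315--388.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Homog\'en\'eit\'e de certaines distributions sur les groupes $p$-adiques}, Publ. Math. IH\'ES \textbf{81} (1995), 25--72.

\end{thebibliography}

\end{document}
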